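\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}\z@{.5\linespacing}{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\itm}[1]{\langle #1\rangle}

\title[Work-efficient coloring in $\poly(\log\log n)$ depth]{Work-efficient parallel deterministic $(\Delta+1)$-coloring in $\poly(\log\log n)$ depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a simple graph with $n$ vertices and $m$ edges, given by adjacency arrays, can be $(\Delta+1)$-colored deterministically on an \textsc{arbitrary} CRCW PRAM in $O(n+m)$ work and $\poly(\log\log n)$ depth. Previous algorithms have depth $\poly(\log n)$.
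\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$. A $(\Delta+1)$-coloring gives each vertex one of the colors $0,\dots,\Delta$ so that adjacent vertices differ. One processor finds such a coloring greedily in $O(n+m)$ time. We ask how small the depth of a parallel algorithm can be if its work, the total number of operations, is to remain $O(n+m)$.

With randomness, $O(\log n)$ rounds of color trials suffice. Luby \cite{Lub93} derandomized these trials with a polylogarithmic overhead in work, and Han \cite{Han96} improved the bounds to $O((n+m)\log^2n)$ work and $O(\log^2n\log\log n)$ depth. For the related maximal independent set problem, Ghaffari and Grunau \cite{GG25} lowered the overhead to $\poly(\log\log n)$.

\paragraph{State of the Art.}
Hutton and Melrod \cite{HM26} and, independently, Ghaffari and Jiang \cite{GJ26} gave deterministic $(\Delta+1)$-coloring algorithms with $O(n+m)$ work and $\poly(\log n)$ depth. Both use exact prefix sums, which require depth $\Omega(\log n/\log\log n)$ on a CRCW PRAM with polynomially many processors \cite{BH89}. Exact counting appears hard to avoid: once part of a clique on $\Delta+1$ vertices is colored, the remaining vertices must be matched exactly with the remaining colors. Randomized distributed algorithms do use a sublogarithmic number of rounds \cite{HSS18,CLP20,HKNT22}, but in that model counting within a neighborhood is free. We know of no earlier PRAM algorithm of sublogarithmic depth for general graphs, even with randomness.

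\paragraph{Our Contributions.}
We reduce the depth exponentially and keep the work linear.

\begin{theorem}[cf.\ Section~\ref{sec:algorithm}]\label{thm:main}
Given the adjacency arrays of any graph, an \textsc{arbitrary} CRCW PRAM can deterministically compute a $(\Delta+1)$-coloring in $O(n+m)$ work and $\poly(\log\log n)$ depth.
\end{theorem}

Thus coloring takes exponentially less depth than computing the parity of $n$ bits. The outline of the algorithm comes from randomized coloring. Vertices with sparse neighborhoods gain \emph{slack} when two of their neighbors receive the same color \cite{Ree98,EPS15}, and the other vertices form almost-cliques \cite{Ree98,HSS18}. In an almost-clique, a matching of non-edges provides slack \cite{ACK19}, and a leader hands out distinct colors \cite{HSS18,HKNT22}. Three further ideas let us do this deterministically and with approximate counting alone.

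First, the input already contains the exact matching that an almost-clique needs: the cells of its leader's adjacency array can be identified with the colors. We preserve this identification by swaps, and permute the cells to avoid conflicts with the outside.

Second, we find non-edges in the neighborhoods without inspecting $\Delta^2$ pairs per vertex. We color the graph with slightly more than $\Delta$ residues modulo a prime, and inspect only pairs whose colors differ by $z,2z,4z,\dots$. If few non-edges appear, the neighborhood is nearly determined by a typical one of its vertices. There are then only $O(m/\Delta^2)$ essentially different neighborhoods, which we search exhaustively.

Third, each derandomization step fails on a $1/s$ fraction of its instance at an overhead of $s^{O(1)}$. As the instance shrinks, $s$ can grow doubly exponentially. Slack generation cannot be retried in this way, and for it we prove a selection lemma with no exceptions.

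We use the write rule of \cite{GJ26}, which is stronger than the \textsc{common} rule of \cite{HM26}, and a polynomial address space. We have not optimized the exponent of $\log\log n$. The proof needs all vertices to have the same palette, and it does not extend to the $({\deg}+1)$-coloring and independent set results of \cite{HM26}.

\paragraph{Paper Organization.}
Sections~\ref{sec:conc} and~\ref{sec:part} contain the derandomization tools. Section~\ref{sec:slack} colors instances that have slack, Section~\ref{sec:generate} creates slack, and Section~\ref{sec:algorithm} completes the algorithm.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Model of computation.}
When several processors write to one cell, an unspecified one succeeds; our bounds hold for every outcome. Words have $\Theta(\log n)$ bits and support arithmetic and bitwise operations. There are polynomially many memory cells, initially zero, so a table may be indexed by $O(1)$ words. Only $O(n+m)$ cells are touched. As in \cite{HM26,GJ26}, each vertex has an unsorted array of its neighbors, whose length is its degree.

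Put $\lambda:=\lceil\log_2n\rceil$ and $\ell:=\lceil\log_2\lambda\rceil$, where $n$ always refers to the input graph and is assumed large. A procedure is \emph{fast} if it is deterministic and has depth $\ell^{O(1)}$. All names and parameters are at most $n^{O(1)}$, so their logarithms are at most $\lambda^2$.

\paragraph{Basic subroutines.}
For fixed $\eps>0$ and integers $a_1,\dots,a_k\ge0$, Goldberg and Zwick \cite{GZ95} compute $0=b_0,b_1,\dots,b_k$ with $b_i-b_{i-1}\ge a_i$ and $b_i\le(1+\eps)(a_1+\dots+a_i)$ in $O(k)$ work and $O(\log\log k)$ depth. The same bounds hold for finding a minimum, and the nearest marked cell to the left of every cell \cite{BSV93}. These routines allocate processors and approximate nonnegative sums. We also use the following fast operations on an array of length $k$. All but linking take $O(k)$ work.

\emph{Filtering.} The marked entries can be moved to an array at most $1.1$ times as long as their number, and truncated to approximately any desired number. Duplicates can be removed by a concurrent write.

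\emph{Estimating.} The number of marked entries can be found within a factor $1\pm\lambda^{-c}$, for any constant $c$. Filter them, and subtract from the length of the result a recursive estimate of its number of empty cells. The counts decrease tenfold at each level, so $O(\ell)$ levels suffice. \emph{All comparisons of counts with thresholds use these estimates}, and our constants leave room for the error.

\emph{Linking.} Each entry can be linked to the next entry with the same key in $O(k\lambda^2)$ work. For each key, mark the dyadic intervals containing it. By reading the marks on left siblings, an entry learns in which intervals it is the first with its key, and records itself there. Its successor is the first entry in the lowest marked right sibling. Pointer jumping then counts the occurrences of each key up to any polylogarithmic cutoff.

\emph{Majority.} If $k\ge\lambda^2$ and one key fills $9/10$ of the array, it can be found. In each block of $\lambda$ cells, cancel unequal keys along a binary tree, as in the Boyer--Moore vote. The key wins at least $3/4$ of the blocks, so each of its bits is found by an estimate over the blocks.

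\begin{lemma}\label{lem:amplify}
Let $a\ge1$ be constant. Suppose that for every $s\ge2$ a fast procedure reduces any instance of integer size $M$ to one of size at most $M/s$ in $O(MBs^a)$ work. Then $O(\ell)$ calls reduce the size to zero in $O(MB)$ total work.
\end{lemma}
\begin{proof}
When the size is known to be at most $M/r$, use $s=\max\{2,r^{1/(2a)}\}$, rounded to a power of two. This call costs $O(MB/\sqrt r)$, and $r$ grows doubly exponentially.
\end{proof}

\section{Concentration problems}\label{sec:conc}

\subsection{Small sample spaces}
Consider $\nu$ independent variables, each uniform on $k$ values, where $k\ge2$ is a power of two. By \cite{NN93,AGHP92}, there is a multiset of $(k^j\delta^{-1}\log\nu)^{O(1)}$ assignments on which any $j$ variables are within $L_1$ distance $\delta$ of uniform. When this size is $n^{O(1)}$, the value of a variable is computed fast in $(j\log(k\nu/\delta))^{O(1)}$ work, since the construction uses only inner products and polylogarithmic powers in binary fields of degree $O(\lambda)$.

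A \emph{term} is a $[0,1]$-valued function of at most four variables. A \emph{$(t,K)$-sum} is a sum of $t$ terms, possibly zero, each correlated with at most $K$ of the terms. We call $t$ its size. Expectations refer to fully independent variables.

\begin{lemma}\label{lem:tail}
Let $s\ge2$ and $K\ge\max\{k,\log s\}$. There is a space $\Omega$ as above, of size $(Ks\log\nu)^{O(1)}$, such that every $(t,K)$-sum $Y$ with $t\ge K^{20}$ satisfies $|Y-\E Y|\le t/K$ on all but a $1/s$ fraction of $\Omega$.
\end{lemma}
\begin{proof}
Let $p$ be the least even integer with $K^p\ge2s$, so $p\le3K$. By hypercontractivity \cite[Theorem~10.21]{OD14}, a sum $f$ of functions of four variables each satisfies $\|f\|_p\le(pk)^2\|f\|_2$. The variance of $Y$ is at most $tK$, so
\[
\|Y-\E Y\|_p\le9K^4\sqrt{tK}\le t/K^2.
\]
Take $j=4p$ and $\delta=K^{-2p}$. The power $(Y-\E Y)^p$ expands into $t^p$ functions of at most $4p$ variables, each bounded by $1$ in absolute value. Its average over $\Omega$ is therefore at most $2(t/K^2)^p$. Markov's inequality bounds the exceptional fraction by $2K^{-p}$.
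\end{proof}

\subsection{Implementation in linear work}
To remove the factor $\log\nu$ we shorten the names of the variables. The word-level counting below is also used in \cite{GJ26}.

\begin{lemma}\label{lem:hash}
Given $M$ pairs of distinct names and $\delta\le1/2$, a map $g$ from names to $\delta^{-O(1)}$ values that identifies at most $\delta M$ of the pairs can be found fast in $M\delta^{-O(1)}+\lambda^{O(1)}$ work. Evaluating $g$ is fast and costs $O(\log(1/\delta))$.
\end{lemma}
\begin{proof}
If $\delta\le1/\lambda$, try all moduli up to $\delta^{-3}$ and keep an approximately best one. This succeeds because the difference of two names has $O(\lambda)$ prime factors.

Otherwise, cut each name into $O(1)$ pieces of $\lambda/2$ bits and encode them with a binary code of constant rate and relative distance \cite{Jus72}, tabulated once in $O(n)$ work. Some coordinate separates a constant fraction of the pairs. Choose one, repeat $O(\log(1/\delta))$ times on the unseparated pairs, and let $g$ consist of the chosen coordinates. To find a coordinate, add up the xors of the codewords in blocks of $\lambda^2$ pairs along binary trees, keeping the $j$th bits of all counters together in $O(1)$ words. An addition at height $i$ costs $O(i)$, so the total work is linear. Then unpack the counters and approximately sum each coordinate over the blocks.
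\end{proof}

This lemma is invoked $\lambda^{O(1)}$ times in all, so we omit its additive term from now on. The next proof cuts sums into bundles, as in \cite{GG25,GJ26}.

\begin{lemma}\label{lem:engine}
Let $s\ge2$, $K\ge\max\{k,\log s,100\}$ and $\lambda^{-O(1)}\le\eps\le1$. Suppose we are given $(t,K)$-sums of sizes $t\ge K^{40}$ and total size $M$, whose terms are indicators computable in constant time. In $M(Ks)^{O(1)}$ work, a fast procedure finds an assignment and flags sums of total size at most $M/s$, so that each unflagged sum satisfies
\[
|Y-\E Y|\le t/K+\eps\,\E Y.
\]
The value of any variable can then be computed fast in $K^{O(1)}$ work.
\end{lemma}
\begin{proof}
Put $b=K^{40}$ and $s'=100Ks$. Cut each sum into bundles of $b$ terms; padding at most doubles its size. Apply Lemma~\ref{lem:hash} with $\delta=1/(8b^2s')$ to the pairs of variables in each bundle. Then $g$ is injective on all but a $1/s'$ fraction of the bundles. Let $\Omega$ be the space of Lemma~\ref{lem:tail} with parameters $K^2$ and $s'$ on the range of $g$, and give each variable $x$ the value of $g(x)$.

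For every point of $\Omega$ and every bundle $Y'$, estimate $Y'$ and $\E Y'$. This allows us to accept all bundles with $|Y'-\E Y'|\le b/K^2$, and only bundles with $|Y'-\E Y'|\le2b/K^2+\eps\E Y'$. On average at most a $2/s'$ fraction is rejected, so we find a point rejecting at most a $3/s'$ fraction. Flag each sum in which more than a $1/(8K)$ fraction is rejected. The flagged sums have total size at most $M/s$. Any other sum has error at most $2t(2/K^2+1/(7K))+\eps\E Y$.
\end{proof}

\subsection{Selection without exceptions}
Suppose there are \emph{items}, each with a list of at most $K$ other items that \emph{block} it. A \emph{request} is a set of three items, none of which blocks another. Its \emph{support} consists of these items and their blockers. A \emph{family} is a set of requests such that every item lies in at most $K$ of their supports.

\begin{lemma}\label{lem:grant}
For $\lambda\le K\le\lambda^{O(1)}$ there is $Q\le\lambda^{O(1)}$ with the following property. Given families of at least $Q$ requests each and $M$ requests in total, a fast procedure grants at least a $1/Q$ fraction of \emph{every} family in $O(QM)$ work, so that no item of a granted request blocks an item of a granted request.
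\end{lemma}
\begin{proof}
In each of $T$ rounds every item receives a bit. Let $o(b)$ count the ones received by $b$ so far. Each family keeps a subfamily $F$, initially the whole family, and the potential
\[
\Phi:=\sum_{W\in F}\ \sum_{b\text{ blocks an item of }W}2^{o(b)}.
\]
Let $F'$ consist of the requests of $F$ whose three items receive $1$ in the current round, and let $\Phi'$ be its potential after the round. The family \emph{succeeds} if $|F'|\ge|F|/9$ and $\Phi'\le(\Phi+|F|)/5$, as certified by estimates. It then replaces $F$ by $F'$. Otherwise it \emph{fails} and keeps $F$. We will choose the bits so that no family fails more than $f=O(\ell)$ times, with an absolute implied constant.

First we show that this suffices. The quantity $\Phi/|F|+3$ starts at most at $3K+3$. It grows by a factor at most $1.8$ in a success and at most $2$ in a failure. Choose $T=O(\ell)$ with $(3K+3)1.8^T2^f\le2^{T-f-1}$. At the end, call $b$ active if $o(b)\ge T-f$, and grant each request whose items are active and whose blockers are not. All items of requests in $F$ are active, and at most $\Phi/2^{T-f}\le|F|/2$ of these requests have an active blocker. So at least a $9^{-T}/2$ fraction of the family is granted.

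For uniform bits, $\E|F'|=|F|/8$ and $\E\Phi'=3\Phi/16$. Both $|F'|$ and $2^{-T}\Phi'$ are $(3K|F|,K_*)$-sums with $K_*=1000K^22^T$. Take $Q\ge2\cdot9^TK_*^{20}$, and put $B=\max\{K_*,\lambda^6\}$ and $s_i=B^{2^i}$. Lemma~\ref{lem:tail} gives a space $\Omega_i$ of size at most $s_i^a$, for an absolute integer $a$, on which any one family fails with probability at most $1/s_i$. This remains true after xoring the bits with any fixed string.

A family that has failed $g$ times has \emph{level} $g$ and \emph{class} $i(g):=\lfloor g/(8a)\rfloor$. Its \emph{mass} is its original size. Define $M_0=M$ and $M_{g+1}=M_g/\sqrt{s_{i(g)}}$. We maintain that the families that have ever reached level $g$ have total mass at most $M_g$. For $i\ge1$,
\begin{equation}\label{eq:mass}
M_{8ai}\le Ms_{i-1}^{-4a}=Ms_i^{-2a}.
\end{equation}
Hence no family reaches class $2\ell$, and we may take $f=16a\ell$.

The bits of a round are $\omega_0\oplus\dots\oplus\omega_I$, where $\omega_i\in\Omega_i$ and $I$ is the highest nonempty class. Let
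\[
\Psi_i:=\sum_{g:\,i(g)\ge i}\frac{s_{i(g)}}{M_g}\cdot(\text{mass failing at level $g$ in this round}).
\]
For $i=I,\dots,0$, fix $\omega_i$ so as to minimize, within a factor $2$, the average of $\Psi_i$ over $\omega_0,\dots,\omega_{i-1}$. Before $\omega_i$ is fixed, the average of $\Psi_i-\Psi_{i+1}$ is at most $8a$, whatever the seeds already fixed. Thus we end with $\Psi_0\le8a\cdot2^{2\ell+1}\le\sqrt B/T$. The mass failing at level $g$ is then at most $M_{g+1}/T$ per round, which maintains the invariant.

To fix $\omega_i$ we enumerate at most $s_i^{2a}$ tuples $(\omega_0,\dots,\omega_i)$, but evaluate only families of class at least $i$. By \eqref{eq:mass} this costs $M\lambda^{O(1)}$ work, and we enlarge $Q$ to cover it.
\end{proof}

\section{Balanced Partitioning}\label{sec:part}

Consider a set of \emph{elements}, some of which are the cells of disjoint arrays. A \emph{test} is an unordered pair of distinct elements not in a common array. It \emph{passes} under a labeling if its elements have the same label. A \emph{constraint of size $t$} is a set of at most $t$ tests. The following theorem imitates a random labeling. We choose the labels digit by digit, with a degree of independence that varies between digits as in \cite{CRSW13}.

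\begin{theorem}\label{thm:split}
There is a constant $c_0$ such that the following holds. Let $s\ge2$ and $\lambda^{-O(1)}\le\eps\le1/2$, let $q$ be a power of two dividing all array lengths, and let $d\ge(\eps^{-1}\log s)^{c_0}$. Given constraints of sizes at least $qd$ and total size $M$, a fast procedure finds a labeling with $q$ labels and flags constraints of total size at most $M/s$, so that:
\begin{enumerate}[label=(\roman*)]
\item each aligned block of $q$ cells of an array receives every label once;
\item in an unflagged constraint of size $t$ with $t'$ tests, $(t'\pm\eps t)/q$ tests pass.
\end{enumerate}
The work is $M(s/\eps)^{O(1)}$, including listing the passing tests in (ii). The label of any element can then be computed fast in $\sqrt q\,\lambda^{O(1)}$ work.
\end{theorem}
\begin{proof}
Let $c>0$ be a small constant. Write $q=k_1\cdots k_r$, where $\pi_i:=k_1\cdots k_{i-1}$ and $k_i$ is the largest power of two not exceeding $\max\{2,\min\{\pi_i,q/\pi_i\}^c\}$. Then $r=O(\ell)$. Each value occurs $O(1)$ times among the $k_i$, so $\sum1/k_i=O(1)$.

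Digit $i$ of a label takes $k_i$ values. For an element outside the arrays it is a private variable. For position $p\ge0$ of an array it is $(\lfloor p/\pi_i\rfloor\bmod k_i)\oplus X$, where the variable $X$ is indexed by the array, by $\lfloor p/\pi_{i+1}\rfloor$, and by the preceding digits of the label. By induction, each aligned block of $\pi_i$ cells receives each prefix of $i-1$ digits once. This proves (i), and shows that each variable governs at most $k_i$ elements.

A test is alive before step $i$ if its elements agree on the preceding digits. It stays alive exactly when the xor of two distinct variables takes a given value. These events have probability $1/k_i$, and two of them are independent unless they involve the same two variables. Let $x_i$ be $\pi_i$ times the number of live tests in a constraint of size $t$. As long as $x_i\le3t/2$, the number that stay alive is, after filtering, a $(\lceil2t/\pi_i\rceil,k_i^2)$-sum.

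Apply Lemma~\ref{lem:engine} with parameters $K_i=Ck_i^2\eps^{-1}\log s$, $s_i=Ck_is$ and $\eps/\lambda$, where $C$ is a large constant, and discard the flagged constraints. The sizes are at least $dq/\pi_i\ge K_i^{40}$ if $c\le1/80$ and $c_0$ is large. For an unflagged constraint,
\[
|x_{i+1}-x_i|\le3tk_i/K_i+2t\eps/\lambda.
\]
These errors sum to at most $\eps t$, and $x_1=t'$, which gives (ii). The flagged size is $O(\sum M/s_i)\le M/s$. Step $i$ costs $(M/\pi_i)(k_is/\eps)^{O(1)}$ and a label costs $\sum K_i^{O(1)}$, so the work bounds hold for small $c$.
\end{proof}

\begin{corollary}\label{cor:sample}
Given $k$ subsets of a set $U$ and $\lambda^{-O(1)}\le\rho\le1$, a nonempty $Z\subseteq U$ of size $(\lambda/\rho)^{O(1)}$ can be found fast with either of the following guarantees.
\begin{enumerate}[label=(\roman*)]
\item For all but $k/s$ of the sets, the densities in $Z$ and in $U$ differ by at most $\rho$. The work is $k|U|(s/\rho)^{O(1)}$.
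\item If every set has density at least $2\rho$, then $Z$ meets every set. The work is $k|U|\rho^{-O(1)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Add an element $o$, and give each set $S$ the constraint $\{\{o,z\}:z\in S\}$ of size $|U|$. Add $k$ copies of the constraint of $U$ itself. Apply Theorem~\ref{thm:split} with $4s$, with $\eps=\rho/4$, and with the largest admissible $q$; if there is none, take $Z=U$. Some copy is unflagged, and its passing tests define $Z$. This proves (i). For (ii), repeat (i) on the sets not yet met, using Lemma~\ref{lem:amplify}.
\end{proof}

\section{Coloring with slack}\label{sec:slack}

A \emph{list instance} is a graph with color lists $L(v)$ in which every \emph{slack} $|L(v)|-\deg(v)$ is positive. When a vertex is colored, we delete it and remove its color from its neighbors' lists. This never decreases a slack.

\begin{theorem}\label{thm:slack}
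Let $\zeta\ge\lambda^{-O(1)}$. Suppose each vertex of a list instance has a \emph{scale} $\sigma(v)$, a power of two, such that $|L(v)|\le\sigma(v)/2$ and its slack is at least $\zeta\sigma(v)$. Then the instance can be colored fast in $\lambda^{O(1)}\sum\sigma(v)$ work. If all scales are equal, $O(\sum|L(v)|)$ work suffices.
\end{theorem}

We begin with short lists, for which we derandomize the shattering argument of \cite{Bec91,BEPS16}.

\begin{lemma}\label{lem:short}
If all lists have size at most $D$, where $\lambda\le D\le\lambda^{O(1)}$, then the instance can be colored fast in $D^{O(1)}$ work per vertex.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:amplify} it suffices to color all but $N/s$ of the $N$ vertices in $N(Ds)^{O(1)}$ work. Let $r=\max\{40,\lceil\log_Ds\rceil\}$. A \emph{trail} is a walk of at most $6r$ steps with $r$ marked vertices at pairwise distance at least $3$. List all trails, of which there are at most $N(2D)^{7r}$, by doubling. A trail \emph{survives} while its marked vertices are uncolored.

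In a \emph{trial}, each uncolored $v$ tries at most one color and keeps it if no neighbor tries the same. Each color of $L(v)$ is tried with probability $p_v$, the power of two with $1/8<p_v|L(v)|\le1/4$. The indicator that $v$ stays uncolored is at most
\[
Y_v:=1-\mathbf1[v\text{ tries a color}]+\sum_{u\in N(v)}\mathbf1[u,v\text{ try the same color}].
\]
Each summand has mean at most $p_v/4$, so $\E Y_v\le1-\frac34p_v|L(v)|\le29/32$. On a surviving trail the $Y_v$ of the marked vertices are independent. Their product expands into at most $(D+2)^r$ signed indicators, each depending on at most $2r$ variables. On the sample space with $j=2r$ and $\delta=(4D)^{-r}$, of size $D^{O(r)}$, the trail therefore survives with probability at most $2(29/32)^r$. Trying all points, we find a trial that multiplies the number of surviving trails by at most $0.95^r$. After $O(\log D)$ trials at most $ND^{-r}\le N/s$ trails survive.

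If the uncolored component of $v$ has more than $rD^2$ vertices, a surviving trail starts at $v$. Indeed, starting from $\{v\}$, we can repeatedly mark a vertex of the component at distance exactly $3$ from the marked set, and then tour the resulting tree. So at most $N/s$ vertices lie in such components. Find the other components by repeated squaring with a size cutoff. Color each through a maximal independent set in its graph of conflicting vertex--color pairs. Luby's deterministic algorithm \cite{Lub86} does this with work polynomial and depth polylogarithmic in $rD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slack}]
As in \cite{CDP21}, we partition vertices and colors together. To \emph{split by $q$}, apply Theorem~\ref{thm:split} with the two constraints $\{\{v,c\}:c\in L(v)\}$ and $\{\{v,u\}:u\in N(v)\}$ of size $\sigma(v)$ for each $v$. Set aside the owners of flagged constraints, keep only the colors and edges whose tests pass, and divide the scales by $q$. The ratio of slack to scale drops by at most $2\eps$. The ends of a discarded edge now have disjoint lists.

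\emph{General scales.} By Lemma~\ref{lem:amplify} it suffices to reduce $\sum\sigma(v)$ by a factor $s$ with overhead $(\lambda s)^{O(1)}$. Fix the polylogarithmic parameters
\[
\eps=\zeta/20,\qquad d=\lceil(\lambda^2/\eps)^{c_0}\rceil,\qquad B=d\lambda,\qquad k\ge6B/\zeta,\qquad d_1=k^{120},
\]
where $k$ is a power of two. Color the vertices of scale at most $d_1$ by Lemma~\ref{lem:short}. Divide the others into $O(\ell^2)$ groups, so that in each group the scales lie in a range $[D,D^{1+c_1}]$ and their ratios are powers of $d_1$. Here $D\ge d_1$ is a power of two and $c_1>0$ is a small constant. Process the groups in turn, each in three steps.

First, split by $D/d_1$, setting aside at most a $1/(3s)$ fraction of the total scale. All scales now lie between $d_1$ and $S:=d_1D^{c_1}$. Call the present scale of a vertex its \emph{rank}. If $c_1$ is small, we can afford $(\lambda sS)^{O(1)}$ work per vertex in the remaining two steps. In each of them we can therefore set aside at most a $1/(3sD^{c_1})$ fraction of the vertices, and so at most a $1/(3s)$ fraction of the total scale.

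Second, for all ranks $\sigma$ in parallel, split the subgraph of rank $\sigma$ by $q=\sigma/d_1$. In this call, give every vertex $u$ of smaller rank an additional constraint for each $c\in L(u)$. It has size $qd$ and consists of the tests $\{w,c\}$, where $w$ is a neighbor of rank $\sigma$ with $c\in L(w)$. There are at most $\deg(u)\le q$ such tests, so at most $d$ pass. Now every scale is $d_1$, and each color in a list occurs in the lists of at most $B$ neighbors of larger rank.

Third, split every rank by $k$, using one joint call to Lemma~\ref{lem:engine} with $K=k^3$. Each rank has its own variables for the labels of its vertices and of the colors. Besides the two usual sums, give each $u$ a sum counting the pairs $(w,c)$ such that $w$ is a neighbor of larger rank and both $u$ and $w$ keep $c$. It has size $Bd_1$, its nonzero terms have mean $1/k^2$, and terms with different $c$ are independent. If unflagged, its value is at most $3Bd_1/k^2\le\zeta d_1/(2k)$, while the slack of $u$ within its rank is at least $0.6\zeta d_1/k$. Delete all these colors $c$ from the list of $u$. Neighbors of different ranks now have disjoint lists, and each rank is a list instance, so Lemma~\ref{lem:short} colors all vertices not set aside.

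\emph{Equal scales.} We show how to reduce $\sum|L(v)|$ by a constant factor, fast and in linear work. After $O(\ell)$ repetitions, whose costs decrease geometrically, the general algorithm is affordable.

List sizes lie between $\zeta\sigma$ and $\sigma$. Form $O(\ell)$ groups, each with sizes in some range $[\tau/4,\tau]$. This takes linear work: count the keys sequentially in blocks of $\Theta(\ell)$ vertices, and take approximate prefix sums for each key (cf.\ \cite[Lemma~2.1]{HM26}). Process the groups in turn. Update the lists of the group, and skip the vertices whose lists have fallen below $\tau/8$, as these have already shrunk by a constant factor. Split the others using constraint size $\tau$, $\eps=1/10$, $s=8$, and the largest admissible $q$, if any. At least $3/4$ of them remain, with nonempty lists and degrees $O(1)$. Apply Lemma~\ref{lem:hash} to the remaining edges with a small constant $\delta$. Half of the vertices then differ under $g$ from all their neighbors. Among these, a constant fraction share a value of $g$, and each of them takes any color of its reduced list.
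\end{proof}

\section{Derandomizing slack generation}\label{sec:generate}

Let $H$ be the subgraph induced by the $N$ vertices of degree greater than $\Delta/2$, so that $N\Delta\le4m$. Neighborhoods now refer to $H$. We store each in an array of exactly $\Delta$ cells, some of them blank. We assume that $N>\Delta/2$ and that $\Delta$ exceeds a large power of $\lambda$, chosen after all other parameters. \emph{Every construction in this section is fast and takes $O(N\Delta)$ work.}

Fix $\theta=10^{-3}$, $\kappa=10^7$, and a constant $\eta>0$ sufficiently small in terms of $\theta$. Let $\gamma$ be a negative power of $\lambda$, determined in the proof of Lemma~\ref{lem:layers}. Find a prime $q$ between $(1+\gamma)\Delta$ and $(1+2\gamma)\Delta$ by trial division. One exists, since $[x,x+x^{2/3}]$ contains a prime for large $x$ \cite{Ing37}. Theorem~\ref{thm:slack} gives an auxiliary proper coloring $h\colon V(H)\to\Z_q$, whose values we call \emph{residues}.

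With $\kappa+1$ rounds of concurrent writes, list up to $\kappa+1$ neighbors of each residue at each vertex. If $v$ has exactly one neighbor of residue $j$, denote it by $v[j]$; otherwise $v[j]$ is undefined. The \emph{surplus} of $v$ is $\Delta-|h(N(v))|$. It counts the blank cells and the neighbors that lost the first concurrent write, so it can be estimated. Call $v$ \emph{regular} if its surplus is at most $\gamma\Delta$. In that case $v[j]$ is undefined for at most $5\gamma q$ residues.

A \emph{witness} for $v$ is a pair $(u,w)$ of distinct nonadjacent neighbors of $v$ such that $w$ has at most $\kappa$ neighbors of residue $h(u)$. Its \emph{shift} is $h(u)-h(w)$. A \emph{witness set} consists of witnesses with distinct residues $h(u)$.

\subsection{Finding witnesses}

\begin{lemma}\label{lem:layers}
We can construct a set $\Y$ of $\lambda^{O(1)}$ shifts, a set of $O(N/\Delta)$ regular vertices called \emph{centers}, and a partition of $V(H)$ into $O(\ell)$ layers $V_1,V_2,\dots$, with the following properties. The neighborhood of each center contains at least $(1-2\eta)\Delta^2$ ordered adjacent pairs. Every $v\in V_i$ has one of the following:
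\begin{enumerate}[label=(\alph*)]
\item surplus at least $\gamma\Delta/2$;
\item a known witness set of size at least $\gamma\Delta$ with shifts in $\Y$;
\item at least $\gamma\Delta/2$ neighbors in $V_1\cup\dots\cup V_{i-1}$;
\item at least $(1-\eta)\Delta$ common neighbors with a center.
\end{enumerate}
\end{lemma}
\begin{proof}
The irregular vertices form $V_1$. To \emph{peel} is to place in a new layer all unplaced vertices with at least $\gamma\Delta$ placed neighbors; these satisfy (c). We proceed in passes. A pass lets $A$ be the set of unplaced vertices, peels, and then treats some of the vertices still unplaced, called \emph{clients}. Each client has at most $2\gamma q$ neighbors outside $A$. The clients shown to satisfy (b) or (d) form a new layer. A pass has a parameter $\beta$ with $\sqrt\gamma\le\beta\le\lambda^{-2}$.

\emph{Tight clients.} For a client $v$ and $j,y\in\Z_q$, let $w=v[j]$ and $u=v[j+y]$. The \emph{step} $(j,y)$ is \emph{void} if one of $w$, $u$, $w[j+y]$ is undefined. Otherwise it is \emph{closed} if $w[j+y]=u$, and \emph{open} if not. An open step gives a witness $(u,w)$ with shift $y$.

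Let $i$ range over $0\le i<\lceil\log_2q\rceil$. A multiplier $z\ne0$ is \emph{bad} for $w\in A$ if $w[h(w)+2^iz]$ is undefined for some $i$. Only an $O(\gamma\lambda)$ fraction of the multipliers are bad for $w$. A multiplier \emph{suits} $v$ if it is bad for at most $\beta q$ neighbors of $v$ in $A$. Suppose $v$ has been given such a $z$. Then each shift $2^iz$ has at most $2\beta q$ void steps. If one of them has $\beta q$ open steps, we add it to $\Y$, and $v$ satisfies (b). Otherwise we call $v$ \emph{tight}; each shift $2^iz$ then has at most $4\beta q$ steps that are not closed.

\emph{Anchors.} For a tight client define
\[
E(v,j):=\sum_i2^{-i}\,\bigl|\{0\le t<2^i:\ (j+tz,\,2^iz)\text{ is not closed}\}\bigr|.
\]
Call $j$ an \emph{anchor} of $v$ if $v[j]\in A$ and $E(v,j)\le\eta/100$. The average of $E(v,j)$ over $j$ is $O(\beta\lambda)$, so all but an $O(\beta\lambda)$ fraction of the residues are anchors. Ordering the residues as $0,z,2z,\dots$ and using counts on dyadic intervals, we estimate all $E(v,j)$ in $O(q\lambda^2)$ work.

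For $0\le t<q$, walk from $j$ to $j+tz$ by adding $2^iz$ for each set bit $i$ of $t$, in increasing order of $i$. The step for bit $i$ starts at $j+(t\bmod2^i)z$, and each such step is used by at most $q2^{-i}$ values of $t$. Hence all but $qE(v,j)$ walks consist of closed steps. Along a closed step the next vertex is determined by the current vertex and the shift, without reference to $v$. We conclude:
\begin{quote}
If tight clients $v,x$ have the same multiplier and a common anchor $j$ with $v[j]=x[j]$, then $v[j']$ and $x[j']$ are defined and equal for all but $\eta q/40$ residues $j'$.
\end{quote}

\emph{Representatives.} Suppose tight clients have been given anchors. Those with the same pair $(z,v[j])$ elect one of themselves, $x$, which inspects all of its $q^2$ steps. At most $17\gamma q^2$ are void. If fewer than $\eta q^2$ are open, then at least $(1-2\eta)q^2$ are closed. We then make $x$ a center, and its electors satisfy (d). Otherwise at least $\eta q/3$ shifts have at least $\eta q/3$ open steps each. Corollary~\ref{cor:sample}(ii) gives $\lambda^{O(1)}$ shifts that include one of these for every such $x$, and we add them to $\Y$. At that shift each elector of $x$ has at least $\eta q/4$ open steps, so it satisfies (b).

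It remains to choose clients, multipliers and anchors.

\emph{The first pass.} Let $\beta=\sqrt\gamma$. Cut $\Z_q$ into $\lambda^2$ nearly equal intervals, and choose one, $I$, containing the residues of $O(N/\lambda^2)$ vertices. The clients are the unplaced vertices with residue in $I$. For each $y$, estimate the number of $w\in A$ with $w[h(w)+y]$ undefined. From these numbers find one multiplier that is bad for $O(\gamma\lambda N)$ vertices. It suits all but $O(\beta\lambda N)$ clients. By averaging, we then find one residue that is held by $O(N/q)$ vertices and is an anchor of all but $O(\beta\lambda N)$ tight clients. There are $O(N/q)$ representatives, so the pass costs $O(N\Delta)$ and leaves $O(\beta\lambda N)$ clients unplaced.

Peel once more. A vertex that is still unplaced is regular, so it has at least $q/(2\lambda^2)$ neighbors with residue in $I$. All but $2\gamma q$ of them are among the clients just counted. Therefore only $O(\sqrt\gamma\lambda^3N)$ vertices remain.

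\emph{Later passes.} Let $\beta=\lambda^{-2}$, and let every vertex unplaced after the peeling be a client. Given $s$, Corollary~\ref{cor:sample}(i) yields a set $Z$ of $\lambda^{O(1)}$ multipliers such that at most a $\beta/4$ fraction of $Z$ is bad for $w$, for all but $\beta|A|/(4s)$ vertices $w\in A$. A client with at most $\beta q/4$ exceptional neighbors is suited by some $z\in Z$, and at most $|A|/s$ clients have more. Next, every tight client has at least $q/2$ anchors that are each held by at most $10|A|/q$ vertices of $A$. Corollary~\ref{cor:sample}(ii) gives $\lambda^{O(1)}$ residues containing such an anchor for every tight client.

Thus, for a constant $a$ independent of $\gamma$, the pass has at most $\lambda^a|A|/\Delta$ representatives, costs $|A|\Delta(\lambda s)^a$, and leaves at most $|A|/s$ vertices unplaced. Choose $\gamma=\lambda^{-2a-8}$, so that at most $N/\lambda^a$ vertices remain after the first pass. By Lemma~\ref{lem:amplify}, $O(\ell)$ later passes finish in $O(N\Delta)$ work. As $|A|$ at least halves each time, they have $O(N/\Delta)$ representatives in all.
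\end{proof}

\subsection{Almost-cliques}

\begin{lemma}\label{lem:cliques}
We can construct disjoint sets $C$, called \emph{almost-cliques}, that cover all vertices satisfying (d) and have the following properties:
\begin{enumerate}[label=(\roman*)]
\item $(1-\theta/10)\Delta\le|h(C)|\le|C|\le(1+\theta/10)\Delta$;
\item each vertex of $C$ has at least $(1-2\theta)\Delta$ neighbors in $C$;
\item each vertex outside $C$ has at most $(1-\theta/2)\Delta$ neighbors in $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi=\sqrt\eta$. The \emph{core} of a center $x$ consists of the vertices of $N(x)$ with at least $(1-\xi)\Delta$ neighbors in $N(x)$. By Markov's inequality it has $(1-O(\xi))\Delta$ vertices, each with $(1-O(\xi))\Delta$ neighbors in the core. Since $x$ is regular, the core also has $(1-O(\xi))\Delta$ residues. Two cores that meet share $(1-O(\xi))\Delta$ vertices, so meeting is an equivalence relation. Link equal vertices in the concatenation of all cores, which has length $O(N)$, and keep the first core of each class.

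For each kept core, let $C$ consist of the vertices with at least $(1-\theta)\Delta$ neighbors in it. A vertex finds its only candidate core by the majority routine. We list $C$ by filtering the adjacency arrays of the core. The set $C$ contains the core, and also every vertex satisfying (d) for a center of this class. Only $O(\xi)\Delta^2$ edges leave the core, so $C$ has $O(\xi)\Delta$ further vertices. The three properties follow for small $\eta$.
\end{proof}

For $v\in C$ put $\delta_v:=\Delta-|N(v)\cap C|$ and $a_v:=|C\setminus N[v]|$, so that $\delta_v\le2\theta\Delta$ and $a_v\le3\theta\Delta$. Both are counts of array cells and can be estimated. Let $\mu=\mu_C$ be the average of $\delta_v+a_v$ over $C$.

\begin{lemma}\label{lem:dense}
After enlarging $\Y$ by $\lambda^{O(1)}$ shifts, we obtain one of the following for each $C$ with $\mu\ge10^6|\Y|$:
\begin{enumerate}[label=(\roman*)]
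\item a matching of non-edges of $C$, of size between $\mu/(10^6|\Y|)$ and $\theta\Delta$;
\item for all but $\Delta/50$ vertices of $C$, either surplus at least $\mu/6$ or a witness set of size at least $\mu/2$ with shifts in $\Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\in h(C)$, fix a vertex $C[j]\in C$ of residue $j$. Call $j\notin h(C)$ \emph{light} if at most $\theta\Delta/8$ vertices of $C$ have more than $\kappa$ neighbors of residue $j$. At most $2\mu\Delta$ edges leave $C$, so all but $\mu/100$ residues outside $h(C)$ are light.

For light $j$, consider the shifts $y$ such that $C[j-y]$ exists and has at most $\kappa$ neighbors of residue $j$. There are at least $q/2$ of them. Apply Corollary~\ref{cor:sample}(ii) to these $O(N)$ sets, add the result to $\Y$, and fix one resulting vertex $w$ for each $(C,j)$. Now let $u$ be one of the at most $\kappa$ neighbors of $w$ with residue $j$. By Lemma~\ref{lem:cliques}, for at least $\theta q/4$ of the shifts above, $C[j-y]$ is also nonadjacent to $u$. Apply the corollary to these sets too, and add the result to $\Y$. Now every vertex $u$ of light residue has a known \emph{partner} in $C$: a non-neighbor with at most $\kappa$ neighbors of residue $h(u)$, at a shift in $\Y$.

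Let $\bar a$ be the average of $a_v$. Suppose that $\bar a\ge\mu/(10^5|\Y|)$. Store $C$ in an array of length $L\le1.1|C|$, and classify its $\bar a|C|/2$ non-edges by the sum of their positions modulo $L$. Each class is a matching, and we find one of size at least $\bar a/3$. Truncating it if necessary gives (i).

Otherwise, note that $\delta_v-a_v=\Delta+1-|C|$ is the same for all $v$. It thus equals $\mu-2\bar a$, and so $\delta_v\ge0.99\mu$. All but $\Delta/50$ vertices have $a_v\le100\bar a$, and hence $(a_v+1)(|\Y|+1)\le\mu/100$. Let $v$ be such a vertex with surplus at most $\mu/5$. At least $\delta_v-\mu/5$ residues occur in $N(v)$ but not in $N(v)\cap C$. Pick a neighbor $u$ with each. At most $a_v+1$ of these residues lie in $h(C)$, and at most $\mu/100$ others are not light. A vertex is a partner for at most $|\Y|$ residues, so for at most $(a_v+1)|\Y|$ of them the partner of $u$ lies outside $N(v)$. More than $\mu/2$ residues remain, and each gives a witness.
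\end{proof}

\subsection{Turning witnesses into slack}

In a partial coloring of $H$ from $\{0,\dots,\Delta\}$, the \emph{slack} of $v$ is the number of colors absent from $N(v)$ minus the number of uncolored neighbors. It exceeds the number of blank cells of $v$ plus the number of pairs in any collection of disjoint equally colored pairs in $N(v)$.

\begin{theorem}\label{thm:generate}
For some $R\le\lambda^{O(1)}$, we can construct a proper partial coloring of $H$ from the first $\gamma\Delta/4$ colors with the following properties. Every vertex satisfying (a) or (b) has slack at least $\Delta/R$. In each almost-clique $C$, all but $\Delta/50$ vertices have slack at least $(\mu_C+1)/R$.
\end{theorem}
\begin{proof}
We first compress $h$ to few values. Let $p$ be a prime with $\Delta/p$ about a large power of $\lambda$. For a residue $j=ap+c$ with $0\le a,c<p$ and for $z\in\Z_p$, put $\varphi_z(j):=c+az\bmod p$. Two distinct residues collide for at most one $z$. Each vertex $u$ lists these values of $z$ for its neighbors, using a table of inverses. It then halves $\Z_p$ a total of $2\ell$ times, always keeping the half with fewer listed values. The remaining interval has length at least $p/4^\ell-1$ and contains at most $2\Delta/4^\ell$ listed values. So at least half of its points are listed at most $8\Delta/p$ times, and linking finds these points in $O(\Delta)$ work. Corollary~\ref{cor:sample}(ii) gives a set $Z$ containing such a point $z(u)$ for every $u$. Its size and overhead are powers of $\lambda$ independent of $p$. We may therefore choose $p$ so that the work is $O(N\Delta)$ and $(|Z|+1)p\le\gamma\Delta/4$. Put
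\[
f(u):=\bigl(z(u),\varphi_{z(u)}(h(u))\bigr).
\]
Every vertex has $O(\Delta/p)$ neighbors with its own value of $f$.

Next consider the matched pairs of Lemma~\ref{lem:dense}(i). Call two pairs adjacent if they lie in the same almost-clique or are joined by an edge. This graph has degree at most $5\theta\Delta$, and Theorem~\ref{thm:slack} gives a proper coloring $h'$ of it by $\Z_q$. Both vertices of a pair inherit its value.

Reserve one color for each value of $f$, and $p$ further colors $c_0,\dots,c_{p-1}$. Add $0$ to $\Y$, and define the following items.
\begin{itemize}
\item An item $\itm u$ for each vertex. It is blocked by $\itm{u'}$ for each neighbor $u'$ with $f(u')=f(u)$.
\item A \emph{switch} $\itm{y,j}$ for $y\in\Y\cup\{*\}$ and $0\le j<q$. Distinct switches with the same $j\bmod p$ block each other.
\item An item $\itm{u,y,j}$ for $y\in\Y$, whenever $h(u)\in\{j,j-y\}$ and $u$ has at most $\kappa$ neighbors $u'$ of residue $j$. It is blocked by their items $\itm{u',y,j}$.
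\item An item $\itm{u,*,j}$ whenever $h'(u)=j$.
\end{itemize}
In addition, distinct items of one vertex block each other. Every item has $\lambda^{O(1)}$ blockers.

There are two kinds of requests. The first consists of $\itm u$, $\itm w$ and a private dummy item, where $f(u)=f(w)$. If granted, it gives $u$ and $w$ the color of $f(u)$. The second is $\{\itm{y,j},\itm{u,y,j},\itm{w,y,j}\}$, and gives $u$ and $w$ the color $c_{j\bmod p}$. Any outcome of Lemma~\ref{lem:grant} gives each vertex at most one color. The coloring is also proper. For the first kind this is immediate. For the second, two vertices of one color use the same switch $\itm{y,j}$. If $y=*$, they are nonadjacent by the choice of $h'$. If $y\in\Y$ and they were adjacent, one would have residue $j$ and would block the other.

We give a vertex $v$ families of three types.
\begin{enumerate}[label=(\arabic*)]
\item A witness set gives a request of the second kind for each witness $(u,w)$, where $y$ is its shift and $j=h(u)$.
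\item If $v\in C$, the matched pairs of $C$ inside $N(v)$ give requests with $y=*$. Each pair lies in the neighborhoods of all but $6\theta\Delta+2$ vertices of $C$. So all but $\Delta/50$ vertices of $C$ receive at least half of the pairs.
\item Suppose that $r$ neighbors of $v$ lost the first concurrent write. Keep about $r/\lambda^2$ of them and link them by the key $(h(u),z(u))$. If half have successors, the consecutive pairs give requests of the first kind. Otherwise they have $\Omega(r/(\lambda^2|Z|))$ distinct residues. Pairing one loser of each residue with the winner gives a witness set with shift $0$, which we treat as in (1).
\end{enumerate}
In each family every item lies in $\lambda^{O(1)}$ supports. For the first kind, a vertex is in at most two requests and has $O(\Delta/p)$ neighbors with its value of $f$. For the second kind, the indices $j$ in a family are distinct, a vertex has items with at most $|\Y|+1$ indices, and $O(q/p)$ indices agree modulo $p$.

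Let $Q$ be given by Lemma~\ref{lem:grant}. Discard the families with fewer than $Q$ requests, and truncate the others to about $\Delta/Q$ requests if they are larger. The lemma then runs in $O(N\Delta)$ work, and the granted requests of a family contain a $\lambda^{-O(1)}$ fraction with disjoint vertex pairs. So a witness set, a set of matched pairs in $N(v)$, or a surplus, of size $t$, yields slack at least $t/\lambda^{O(1)}$ at $v$. This also holds when the family was discarded, because slack is always at least $1$. The theorem follows from Lemma~\ref{lem:dense}, with slack $1$ covering the case $\mu_C\le\lambda^{O(1)}$.
\end{proof}

\section{The coloring algorithm}\label{sec:algorithm}

Keep the assumptions of Section~\ref{sec:generate} and start from the coloring of Theorem~\ref{thm:generate}. We only extend it, so slacks do not decrease. By Theorem~\ref{thm:slack}, any set of vertices inducing an instance with slack $\Delta/\lambda^{O(1)}$ can be colored fast in $O(\Delta)$ work per vertex. We apply this to three sets.

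First, color the vertices outside the almost-cliques, one layer at a time from the last to the first. Those satisfying (a) or (b) have slack $\Delta/R$. A vertex satisfying (c) has $\gamma\Delta/2$ neighbors in earlier layers, and these currently use at most $\gamma\Delta/4$ colors. Its slack in the instance induced by its layer is thus at least $\gamma\Delta/4$.

Second, call $v\in C$ \emph{ordinary} if the construction guarantees it slack $(\mu_C+1)/R$ and if $\delta_v+a_v\le100\mu_C$. Choose an ordinary \emph{leader} $x$ and put $C':=C\cap N[x]$. At most $\Delta/25$ vertices of $C$ are not ordinary vertices of $C'$. Color those still uncolored from $I_1:=\{0,\dots,\lfloor\Delta/8\rfloor-1\}$, in all almost-cliques at once. This instance has slack at least $|I_1|-\Delta/25-2\theta\Delta-\gamma\Delta/4\ge\Delta/20$.

Third, all colors used in $C$ lie in $I_1$. So if fewer than $\Delta/2$ vertices of $C$ are uncolored, they have slack at least $\Delta/4$, and we color them.

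In each remaining almost-clique, the uncolored vertices are ordinary and lie in $C'$. Each has at most $\delta_v+a_x\le e_C$ neighbors outside $C'$, for a known integer $e_C=\Theta(\mu_C+1)$. We list these neighbors once by filtering.

\begin{lemma}\label{lem:permute}
Let $I$ be an interval of colors. Suppose each $C$ has an array of $|I|$ cells that are blank or hold distinct uncolored vertices of $C$. In $O(N\Delta)$ work, a fast procedure matches the cells of each array bijectively with $I$ and properly extends the coloring, as follows. For all but $\lambda^{O(1)}e_C$ nonblank cells of $C$, either the vertex receives the color matched to its cell, or that color already occurred in $C'$.
\end{lemma}
\begin{proof}
Let $d$ be the least power of two above $(2\lambda^2)^{c_0}$, with $c_0$ from Theorem~\ref{thm:split}. Cut $I$ and the arrays into segments whose lengths are distinct powers of two. The segments shorter than $d$ contain fewer than $d$ cells in all, and we match them arbitrarily without coloring. Different segments involve different colors and vertices, so we treat them in parallel.

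Consider a segment of length $L\ge d$. We apply Theorem~\ref{thm:split} with $L/d$ labels and $\eps=1/2$. The arrays are this segment of $I$ and the corresponding segments of the unfinished almost-cliques. Each such $C$ has one constraint, of size $Le_C$. For every vertex $v$ in its segment and every neighbor $u\notin C'$, the constraint contains the test $\{v,u\}$ if $u$ lies in one of the arrays, and the test $\{v,c\}$ if $u$ has a color $c$ of the segment.

If $C$ is unflagged, match each of its cells with the color having the same label and the same block number. This is a bijection by Theorem~\ref{thm:split}(i). A vertex takes its color unless it belongs to a passing test of this constraint or the color already occurs in $C'$. A conflict with a neighbor outside $C'$ would give a passing test, so the coloring is proper. At most $2de_C$ tests pass, and $C$ is finished for this segment.

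Repeat with the flagged almost-cliques. By Lemma~\ref{lem:amplify}, all segments together cost $O(\sum_C\Delta e_C)=O(N\Delta)$. Evaluating the labels adds $N\sqrt\Delta\,\lambda^{O(1)}=O(N\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Delta\le\lambda^{O(1)}$, apply Theorem~\ref{thm:slack} with the lists $\{0,\dots,\deg(v)\}$ and one polylogarithmic scale. Otherwise we first color $H$ in $O(N\Delta)=O(m)$ work. If $N\le\Delta/2$, Theorem~\ref{thm:slack} does this directly. If not, perform the steps above, after which only almost-cliques remain.

For each $C$, append the leader $x$ to its own adjacency array and blank all vertices outside $C$. This array has exactly $\Delta+1$ cells, which we index by the colors, and it holds exactly the vertices of $C'$. At least $\Delta/3$ cells outside $I_1$ hold uncolored vertices. Choose distinct such cells $\alpha_0(c)$ and $\alpha_1(c)$ for all $c\in I_1$. This amounts to list coloring a clique on $2|I_1|\le\Delta/4$ vertices, which Theorem~\ref{thm:slack} does in $O(\Delta^2)$ work per almost-clique. Swap the contents of the cells $c$ and $\alpha_0(c)$, so that all cells of $I_1$ hold uncolored vertices.

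Apply Lemma~\ref{lem:permute} to $I_1$ and the vertices in the cells $\alpha_1(c)$. There are no blanks, so afterwards all but $\lambda^{O(1)}e_C$ colors of $I_1$ occur in $C'$. For each color $c$ that occurs, choose a vertex of $C'$ with that color, and swap it with the content of cell $c$. The chosen vertices are distinct and lie in cells outside $I_1$, so these swaps are disjoint. Now only $\lambda^{O(1)}e_C$ uncolored vertices lie in cells of $I_1$.

Let $I_2$ be the interval of the remaining colors, none of which occurs in $C'$. Apply Lemma~\ref{lem:permute} to $I_2$ and the cells it indexes, treating colored vertices as blanks. This leaves $\lambda^{O(1)}e_C$ uncolored vertices in $C$.

Each of them has at most $D_C=\lambda^{O(1)}(\mu_C+1)$ uncolored neighbors and slack at least $(\mu_C+1)/R$. Compute their lists, and truncate any list longer than $3D_C$ to a size between $2D_C$ and $3D_C$. With scales $\Theta(D_C)$, Theorem~\ref{thm:slack} costs $\lambda^{O(1)}(\mu_C+1)^2$ per almost-clique. This is $O(\Delta^2)$ when $\mu_C\le\Delta/R'$, for a suitable $R'\le\lambda^{O(1)}$, and we finish those almost-cliques in this way. In the others the slack is at least $\Delta/(RR')$, and we then finish them with equal scales. This colors $H$.

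The vertices of degree at most $\Delta/2$ in $G$ remain. We color them in three batches by the equal-scale case of Theorem~\ref{thm:slack}, always omitting the colors of colored neighbors.
\begin{itemize}
\item Vertices of degree above $\Delta/16$ use all colors, and have slack at least $\Delta/2$.
\item Among the rest, a vertex of degree above $\lambda$ uses the colors in $[2\sigma,4\sigma)$, where $\sigma$ is the power of two with $\sigma/2<\deg(v)\le\sigma$. Its slack is at least $\sigma$. There are at most $2m/\lambda$ such vertices, so each $\sigma$ can be filtered out separately. Different $\sigma$ use disjoint colors and are treated in parallel.
\item Vertices of degree at most $\lambda$ use $\{0,\dots,\deg(v)\}$ and a common scale $O(\lambda)$.
\end{itemize}
Every list has size $O(1+\deg(v))$, so the three batches cost $O(n+m)$. The whole algorithm is a sequence of $O(\ell)$ fast procedures, and its depth is $\poly(\log\log n)$.
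\end{proof}

\begin{thebibliography}{CRSW13}
\bibitem[ACK19]{ACK19} S. Assadi, Y. Chen, and S. Khanna. Sublinear algorithms for $(\Delta+1)$ vertex coloring. SODA, 2019.
\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H\aa stad, and R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms} 3, 1992.
\bibitem[Bec91]{Bec91} J. Beck. An algorithmic approach to the Lov\'asz local lemma. I. \emph{Random Structures Algorithms} 2, 1991.
\bibitem[BEPS16]{BEPS16} L. Barenboim, M. Elkin, S. Pettie, and J. Schneider. The locality of distributed symmetry breaking. \emph{J. ACM} 63, 2016.
\bibitem[BH89]{BH89} P. Beame and J. H\aa stad. Optimal bounds for decision problems on the CRCW PRAM. \emph{J. ACM} 36, 1989.
\bibitem[BSV93]{BSV93} O. Berkman, B. Schieber, and U. Vishkin. Optimal doubly logarithmic parallel algorithms based on finding all nearest smaller values. \emph{J. Algorithms} 14, 1993.
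\bibitem[CDP21]{CDP21} A. Czumaj, P. Davies, and M. Parter. Simple, deterministic, constant-round coloring in congested clique and MPC. \emph{SIAM J. Comput.} 50, 2021.
\bibitem[CLP20]{CLP20} Y.-J. Chang, W. Li, and S. Pettie. Distributed $(\Delta+1)$-coloring via ultrafast graph shattering. \emph{SIAM J. Comput.} 49, 2020.
\bibitem[CRSW13]{CRSW13} L. E. Celis, O. Reingold, G. Segev, and U. Wieder. Balls and bins: smaller hash families and faster evaluation. \emph{SIAM J. Comput.} 42, 2013.
\bibitem[EPS15]{EPS15} M. Elkin, S. Pettie, and H.-H. Su. $(2\Delta-1)$-edge-coloring is much easier than maximal matching in the distributed setting. SODA, 2015.
\bibitem[GG25]{GG25} M. Ghaffari and C. Grunau. Towards true work-efficiency in parallel derandomization: MIS, maximal matching, and hitting set. FOCS, 2025.
\bibitem[GJ26]{GJ26} M. Ghaffari and C. Jiang. True work-efficiency in parallel derandomization. arXiv:2608.21987, 2026.
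\bibitem[GZ95]{GZ95} T. Goldberg and U. Zwick. Optimal deterministic approximate parallel prefix sums and their applications. ISTCS, 1995.
\bibitem[Han96]{Han96} Y. Han. A fast derandomization scheme and its applications. \emph{SIAM J. Comput.} 25, 1996.
\bibitem[HKNT22]{HKNT22} M. M. Halld\'orsson, F. Kuhn, A. Nolin, and T. Tonoyan. Near-optimal distributed degree+1 coloring. STOC, 2022.
\bibitem[HM26]{HM26} C. Hutton and A. Melrod. Truly work-efficient parallel deterministic $(\Delta+1)$-coloring and maximal independent set. arXiv:2608.08296, 2026.
\bibitem[HSS18]{HSS18} D. G. Harris, J. Schneider, and H.-H. Su. Distributed $(\Delta+1)$-coloring in sublogarithmic rounds. \emph{J. ACM} 65, 2018.
\bibitem[Ing37]{Ing37} A. E. Ingham. On the difference between consecutive primes. \emph{Quart. J. Math.} 8, 1937.
\bibitem[Jus72]{Jus72} J. Justesen. A class of constructive asymptotically good algebraic codes. \emph{IEEE Trans. Inform. Theory} 18, 1972.
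\bibitem[Lub86]{Lub86} M. Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.} 15, 1986.
\bibitem[Lub93]{Lub93} M. Luby. Removing randomness in parallel computation without a processor penalty. \emph{J. Comput. System Sci.} 47, 1993.
\bibitem[NN93]{NN93} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22, 1993.
\bibitem[OD14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[Ree98]{Ree98} B. Reed. $\omega$, $\Delta$, and $\chi$. \emph{J. Graph Theory} 27, 1998.
\end{thebibliography}
\end{document}
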